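\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\solv}{\mathrm{solv}}
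\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\ev}{ev}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Solvable points, Artin's conjecture and two-dimensional local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximal abelian extension of $\C((x,y))$ is a $C_1$ field. This is the analogue for $\C((x,y))$ of Artin's conjecture on $\Q^{\ab}$. More generally, let $K$ be the fraction field of a two-dimensional excellent henselian local domain with algebraically closed residue field of characteristic $0$. We prove that every rationally connected variety over $K$ has a point over an abelian extension of $K$. In mixed characteristic, for example over the fraction field of $\Z_p[[x]]$, we prove the same statement with solvable extensions in place of abelian ones.
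\end{abstract}

\tableofcontents

\section{Introduction}

In a 1952 paper \cite{La}, Lang recorded a conjecture of Artin: every form of degree $d$ in more than $d$ variables over $\Q^{\ab}$ has a nontrivial zero. In other words, $\Q^{\ab}$ is a $C_1$ field. The same question can be asked of the maximal abelian extension $K^{\ab}$, or the maximal solvable extension $K^{\solv}$, of any field $K$. It asks whether equations of low degree in many unknowns can be solved by radicals.

In this paper we answer the question for $\C((x,y))$, and for the fraction fields of many other two-dimensional local rings.

\subsection{Abelian and solvable points}

All varieties below are over fields of characteristic $0$. A \emph{rationally connected} variety is understood to be smooth, projective and geometrically rationally connected. Smooth hypersurfaces of degree $d\le n$ in $\Pb^n$, with $n\geq 2$, are the basic examples.

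\begin{definition}[{\bf Abelian point, solvable point}]
An \emph{abelian point} of a $K$-variety $X$ is an element of $X(K^{\ab})$. A \emph{solvable point} is an element of $X(K^{\solv})$.
\end{definition}

\begin{problem}\label{problem:main}
For which fields $K$ does every rationally connected $K$-variety have an abelian point, or at least a solvable point? For which $K$ is $K^{\ab}$, or $K^{\solv}$, a $C_1$ field?
\end{problem}

Over an arbitrary field little is known. Brauer \cite{Br} proved that a form of degree $d$ in sufficiently many variables has a solvable zero, and Wooley \cite{Wo} gave bounds that are doubly exponential in $d$. P\'al \cite{Pa} proved that geometrically rational surfaces have solvable points.

The theorem of Graber--Harris--Starr \cite{GHS} settles Problem~\ref{problem:main} for the function field of a curve over $\C$. It also produces abelian points when the field of constants is $\C((t))$, and solvable points when it is $\Q_p$, since one can pass to the algebraic closure of the constants. The field $\C((x,y))$ is not the function field of a curve over $\C((x))$, and this argument does not apply to it.

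Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{COP} proved that $\C((x,y))^{\ab}$ has cohomological dimension at most $1$, and Harbater \cite{Ha} proved that its absolute Galois group is free. These results give abelian points on homogeneous spaces of connected linear groups. They do not give the $C_1$ property: a field of cohomological dimension $1$ need not be $C_1$ \cite{Ax}, and can even carry a cubic surface with no rational point \cite{CM}.

\subsection{Two-dimensional local rings}

Our main result is the following.

\begin{theorem}[{\bf Abelian and solvable points}]\label{thm:main}
Let $R$ be a two-dimensional excellent henselian local domain with residue field $k$, and suppose that its fraction field $K$ has characteristic $0$. Let $X$ be a rationally connected $K$-variety.
\begin{enumerate}
\item If $k$ is algebraically closed of characteristic $0$, then $X$ has an abelian point.
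\item If the absolute Galois group of $k$ is prosolvable, then $X$ has a solvable point.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\bf The analogue of Artin's conjecture}]\label{thm:C1}
In case (1) of Theorem~\ref{thm:main} the field $K^{\ab}$ is $C_1$. In case (2) the field $K^{\solv}$ is $C_1$.
\end{theorem}

\begin{examples}
Case (1) includes $\C((x,y))$ and the field of meromorphic germs at a point of a normal complex surface. Case (2) includes $\R((x,y))$, $\Q_p((x,y))$ and the fraction field of $\Z_p[[x]]$.
\end{examples}

\subsection{The scope of the theorem}

The bound on the number of variables cannot be improved, even for nonsingular forms.

\begin{proposition}[{\bf Sharpness}]\label{prop:sharp}
For every $d\geq 5$ there is a smooth hypersurface of degree $d$ in $\Pb^{d-1}$ over $\C((x,y))$ with no solvable point.
\end{proposition}

Klein \cite{Kl} proved that, after an accessory square root, every $A_5$-extension of a field containing $\C$ comes from the icosahedral cover $\Pb^1\to\Pb^1/A_5$. Over $\C((x,y))$, any rationally connected $G$-variety provides such a normal form.

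\begin{corollary}[{\bf Normal forms for Galois extensions}]\label{cor:Klein}
Let $G$ be a finite group acting faithfully on a rationally connected complex variety $V$, and let $V^\circ\subset V$ be the locus where the action is free. Every $G$-torsor over $\C((x,y))$ becomes a fiber of $V^\circ\to V^\circ/G$ over some finite abelian extension.
\end{corollary}

\subsection{Global fields of functions}

Our methods are local, and they say nothing about Artin's conjecture for $\Q$. They also leave the following open.

\begin{problem}\label{problem:open}
Does Theorem~\ref{thm:main}(1) hold when $k$ is algebraically closed of characteristic $p$? Does every rationally connected variety over $\C(s,t)$ have an abelian point, or a solvable point?
\end{problem}

The second question is the barrier to going beyond dimension two. The field $\C(x/z,y/z)$ maps isomorphically onto the residue field of the order valuation of $\C((x,y,z))$. Hence, by specialization, the analogue of Theorem~\ref{thm:main} for $\C((x,y,z))$ would answer it. For abelian points this would prove, for $\C(s,t)$, the conjecture going back to Bogomolov that $K^{\ab}$ has cohomological dimension at most $1$; see \cite{CGR}.

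\subsection{Historical remarks}

We regard $K$ as the field of functions on a compact non-archimedean curve. After adjoining radicals, $X$ has points locally on this curve. We cut the curve into pieces that meet along finitely many thin annuli. After adjoining more radicals, the two local points on each annulus are joined by a very free rational curve. A function that is tiny at one end of the annulus and huge at the other then interpolates between them, and Newton's method removes the error.

Several of these ingredients have a history. Patching over such fields was developed by Harbater--Hartmann--Krashen \cite{HHK}, mainly for torsors and homogeneous spaces. The use of covers of analytic curves that overlap at irrational (``type 3'') points is due to Mehmeti \cite{Me}. Roth--Starr \cite{RS} used rational curves over local fields to pass between local sections in the study of weak approximation. The use of radicals to remove local obstructions is the mechanism of \cite{COP}. Our form of Newton's method follows Elkik \cite{El}, and the final gluing is modelled on the gluing of sprays in Oka theory \cite{Fo}. The example in Proposition~\ref{prop:sharp} uses the reduction argument by which P\'al \cite{Pa} found curves with no solvable points.

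\section{The analytic curve of a two-dimensional local ring}

In this section we set up the analytic curve, describe its points, and prove the version of Newton's method that we need.

\subsection{Definitions}

\begin{convention}\label{conv}\mbox{}
\begin{enumerate}
\item Until \S\ref{section:proofs}, $R$ is a \emph{complete normal} local domain of dimension $2$, with maximal ideal $\mf$, residue field $k$, and fraction field $K$ of characteristic $0$.
\item We fix a nonzero $\delta\in\mf$, divisible by $p$ if $k$ has characteristic $p>0$. We put $A=R[1/\delta]$, which is a $\Q$-algebra.
\item Whenever the word \emph{admissible} is used, we assume that $k$ is as in case (1) or case (2) of Theorem~\ref{thm:main}. A finite Galois extension is admissible if its group is abelian in case (1), and solvable in case (2). Admissible extensions are closed under compositum.
\end{enumerate}
\end{convention}

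The ring $A$ is a complete Tate ring with ring of definition $R$. Let $\Dc=\Spa(A,R)$ be its adic spectrum. Let $\Mc\subset\Dc$ be the set of rank one points, that is, of semivaluations $v\colon A\to\R\cup\{\infty\}$ with $v\geq 0$ on $R$ and $v(\delta)=1$. We give $\Mc$ the topology of pointwise convergence, in which it is compact and Hausdorff \cite[\S1.2]{Be}. We write $\Hc(v)$ for the completed residue field at $v$. The fraction field of the image of $A$ is dense in $\Hc(v)$.

We use additive notation at all points of $\Dc$. Thus $v(f)\le v(g)+m/N$ means $|g^N\delta^m|\le|f^N|$. Every point of $\Dc$ has a unique generization in $\Mc$. A strict inequality at the generization holds at the point, and a weak inequality at the point holds at the generization.

A rational subset $V\subset \Dc$ is a \emph{wide neighborhood} of $v\in\Mc$ if there is an open set $V^\circ\subset\Mc$ containing $v$ such that $V$ contains every point whose generization lies in $V^\circ$. This holds if $V$ is defined by inequalities that are strict at $v$. Distinct points of $\Mc$ have disjoint wide neighborhoods.

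Since $R$ is noetherian, we have the following; see \cite[Theorems 2.2 and 2.5]{Hu} and \cite[Theorem 2.7.7]{KL}.

\begin{theorem}[{\bf Huber, Kedlaya--Liu}]\label{thm:acyclic}
The structure presheaf $\Oc$ of $\Dc$ is a sheaf, and $\Oc(\Dc)=A$. For a finite cover of a rational subset $U$ by rational subsets, the augmented \v{C}ech complex of any finite projective $\Oc(U)$-module is exact. Every invertible sheaf on $\Dc$ comes from an invertible $A$-module.
\end{theorem}

If $L/K$ is finite, the integral closure $R_L$ of $R$ in $L$ is again a complete normal local domain of dimension $2$. We write $A_L$, $\Dc_L$, $\Mc_L$ for the corresponding objects, formed with the same $\delta$. The map $\Mc_L\to\Mc$ is continuous with finite fibers, and $\Hc(w)$ is finite over $\Hc(v)$ when $w$ lies above $v$.

\subsection{Points of the curve}

Call $v\in\Mc$ \emph{divisorial} if it is a valuation of $K$ centered at $\mf$ whose residue field is transcendental over $k$. By \cite[Theorem 1]{Ab}, such a $v$ is discrete, and its residue field is finitely generated of transcendence degree $1$ over $k$.

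\begin{lemma}[{\bf Non-divisorial points}]\label{lemma:nondiv}
If $v\in\Mc$ is not divisorial, then every finite Galois extension of $\Hc(v)$ is admissible.
\end{lemma}

\begin{proof}
There are three possibilities.
\begin{enumerate}
\item[(a)] The support of $v$ is a nonzero prime $\mathfrak p$. Then $R/\mathfrak p$ is a complete local domain of dimension $1$. So $\Hc(v)$ is its fraction field, which is discretely valued with residue field finite over $k$.
\item[(b)] The support is zero and the center of $v$ on $R$ is a prime $\mathfrak q$ of height one. Then $v$ is discrete. Its residue field is the fraction field of $R/\mathfrak q$, a complete discretely valued field with residue field finite over $k$.
\item[(c)] The support is zero, the center is $\mf$, and the residue field is algebraic over $k$.
\end{enumerate}
The inertia group of a henselian field is always prosolvable, which proves the lemma in case (2). In case (1), the fields in (a) and (c) are henselian with algebraically closed residue field of characteristic $0$, so their absolute Galois groups are abelian. The field in (b) is isomorphic to $k((u))((t))$, with absolute Galois group $\widehat\Z^2$.
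\end{proof}

\begin{lemma}[{\bf Irrational points}]\label{lemma:irr}
Let $z,z'\in A$ be nonzero and let $a\in\R$ be irrational. There are only finitely many $v\in\Mc$ with $v(z),v(z')<\infty$ and $v(z)-v(z')=a$. Each of them is a valuation of $K$ whose value group has rational rank $2$.
\end{lemma}

\begin{proof}
Points of type (a) above take rational values, so $v$ is a valuation of $K$. By \cite{Li} there is a proper birational morphism $\Sigma\to\Spec R$, with $\Sigma$ regular, on which the divisors of $\delta$, $z$ and $z'$ are supported on a simple normal crossings divisor. Let $s$ be the center of $v$ on $\Sigma$. If $s$ lay on at most one component of this divisor, then $v(z/z')$ would be a rational multiple of $v(\delta)=1$. So $s$ is one of the finitely many crossing points.

Let $t_1,t_2$ be local equations of the two components through $s$. Both $\delta$ and $z/z'$ are units times monomials in $t_1,t_2$, and their values $1$ and $a$ are linearly independent over $\Q$. Hence $v(t_1)$ and $v(t_2)$ are determined by $s$, and they are linearly independent over $\Q$. Modulo any power of the maximal ideal, an element of $\Oc_{\Sigma,s}$ is a sum of distinct monomials in $t_1,t_2$ with unit coefficients. Distinct monomials have distinct values. So $v$ is determined by $s$, and its value group is $\Z v(t_1)+\Z v(t_2)$.
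\end{proof}

\subsection{Newton's method}

A \emph{Banach $A$-algebra} is a complete Tate ring $S$ with a continuous homomorphism $A\to S$. Examples are the rings $\Oc(U)$ for $U$ rational, and the finite extensions of the fields $\Hc(v)$. We choose a ring of definition $S_0$ containing the image of $R$, and put $\|f\|=\inf\{2^{-n}: f\in\delta^nS_0\}$.

\begin{lemma}[{\bf Newton's method}]\label{lemma:newton}
Let $S$ be a Banach $A$-algebra, and let $Y\subset\Ab^n_S$ be a closed subscheme, smooth over $S$, with equations $g=(g_1,\dots,g_r)$. Below, $S\to S'$ denotes a continuous homomorphism of Banach $A$-algebras.
\begin{enumerate}
\item For each integer $h\geq0$ there is an integer $c$, independent of $S'$, with the following property. If $y\in (S')^n$ and the coordinates of $\delta^hy$ and $\delta^{-c}g(y)$ are power-bounded, then $Y(S')\neq\emptyset$.
\item Let $y\in Y(S)$, and let $E=y^*T_{Y/S}\subset S^n$. There is an $S$-linear projector $\pi\colon S^n\to E$, and there is a power series
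\[\sigma(u)=y+\pi(u)+(\text{terms of degree}\geq2)\]
in $u=(u_1,\dots,u_n)$, convergent near $0$, with $g(\sigma(u))=0$.
\item In the situation of (2), two points of $Y(S')$ that are sufficiently close to $y$ and have the same image under $\pi$ are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=(g_1,\dots,g_r)\subset S[T]$. By smoothness, $S[T]/I^2\to S[T]/I$ has a section. So there is a polynomial map $\rho\colon\Ab^n_S\to\Ab^n_S$ with
\[\rho=T+\sum_a g_aP_a,\qquad g_l\circ\rho=\sum_{a,b}g_ag_bQ_{lab}.\]

For (1), choose a ring of definition $S_0'$ of $S'$ that contains the image of $S_0$ and the given power-bounded elements. There is an $e\geq 0$, depending only on $h$ and on the coefficients of the $P_a$ and $Q_{lab}$, such that these polynomials take values in $\delta^{-e}S_0'$ on $(\delta^{-h}S_0')^n$. If $g(y)\in\delta^cS_0'$ with $c>e$, then $\rho(y)-y\in\delta^{c-e}S_0'$ and $g(\rho(y))\in\delta^{2c-e}S_0'$. So for $c=e+1$ the iterates of $y$ under $\rho$ converge to a point of $Y(S')$.

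For (2), we have $\rho(y)=y$. Put $\pi=d\rho_y$. The first formula above shows that $\pi$ is the identity on $E$, and the second shows that its image lies in $E$. For $N$ large, the iteration in (1) applies to the point $y+\delta^Nu'$ over the Tate algebra $S\langle u'_1,\dots,u'_n\rangle$. Put $u=\delta^Nu'$. Each iterate has constant term $y$ and linear term $\pi(u)$, so the limit is the required $\sigma$.

For (3), let $y',y''\in Y(S')$ be within $\epsilon$ of $y$. Both are fixed by $\rho$, so Taylor's formula gives $\|y'-y''-\pi(y'-y'')\|\le C\epsilon\|y'-y''\|$ for a constant $C$. If $C\epsilon<1$ and $\pi(y'-y'')=0$, then $y'=y''$.
\end{proof}

\begin{lemma}[{\bf Spreading out a point}]\label{lemma:spread}
Let $U$ be a wide neighborhood of $v\in\Mc$, and let $Y$ be a smooth affine $\Oc(U)$-scheme with $Y(\Hc(v))\neq\emptyset$. Then $Y(\Oc(V))\ne\emptyset$ for some wide neighborhood $V\subset U$ of $v$.
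\end{lemma}

\begin{proof}
Embed $Y$ in $\Ab^n$ with equations $g$, and let $y\in Y(\Hc(v))$. Choose $h\geq 0$ so that the coordinates of $y$ have value greater than $-h$, and let $c$ be given by Lemma~\ref{lemma:newton}(1). Approximate $y$ by $y'=a/b$, with $a\in A^n$, $b\in A$ and $v(b)<\infty$, so closely that the coordinates of $\delta^hy'$ and $\delta^{-c}g(y')$ have positive value at $v$.

Fix an integer $N>v(b)$. Let $V\subset U$ be the rational subset on which $b$ has value at most $N$ and these coordinates have nonnegative value. The inequalities are strict at $v$, so $V$ is wide. Now apply Lemma~\ref{lemma:newton}(1) with $S'=\Oc(V)$.
\end{proof}

\section{Local points}

In this section we find a single admissible extension of $K$ over which a given rationally connected variety has points everywhere locally. We use the following standard facts in characteristic $0$.

\begin{enumerate}
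\item[(RC1)] Rational connectedness of the fibers is an open condition in a smooth projective family \cite[IV.3.11]{Ko}.
\item[(RC2)] A rationally connected variety over the function field of a curve over an algebraically closed field has a rational point \cite{GHS}.
\item[(RC3)] Let $p,q$ be points, possibly equal, of a rationally connected variety $X$ over an algebraically closed field. There is a morphism $f\colon\Pb^1\to X$ with
\begin{equation}\label{eq:free}
f(0)=p,\qquad f(\infty)=q,\qquad H^1(\Pb^1,f^*T_X(-2))=0.
\end{equation}
This follows from \cite[IV.3.9]{Ko}. When $p=q$, precompose a very free curve through $p$ with a suitable double cover of $\Pb^1$.
\end{enumerate}
We say that two points $p,q\in X(F)$ are \emph{freely joined over $F$} if there is an $f$ as in \eqref{eq:free} defined over $F$.

\subsection{Points over the completed residue fields}

Let $X$ be a smooth projective $A$-scheme with rationally connected generic fiber. All its fibers are nonempty, since it is proper over $A$.

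\begin{proposition}[{\bf Local solvability}]\label{prop:local}
For every $v\in\Mc$, the scheme $X$ has a point over an admissible extension of $\Hc(v)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:nondiv} we may assume that $v$ is divisorial. Write $\Hc=\Hc(v)$. By the Cohen structure theorem, $K$ contains a complete discretely valued field $k_0$ with residue field $k$, on which $v$ induces the given valuation. Namely, take $k((\delta))$ in equal characteristic and the fraction field of a Cohen ring in mixed characteristic. Every finite Galois extension of $k_0$ is admissible. It therefore suffices to find a point of $X$ over $\Hc\bar k_0$.

Choose a unit $u\in\Hc$ whose residue is transcendental over $k$. Then $\Hc$ is a finite extension of the completion of $k_0(u)$, because the ramification index and the residue degree are finite. By Krasner's lemma, the algebraic closure $F$ of $k_0(u)$ in $\Hc$ is dense in $\Hc$.

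By (RC1) there is a smooth affine $\Q$-variety $B$, a smooth family $\mathcal X\subset\Pb^m_B$ with rationally connected fibers, and a point $b\in B(\Hc)$ with $\mathcal X_b=X_\Hc$. The set $B(F)$ is dense in $B(\Hc)$. To see this, take \'etale coordinates on $B$, approximate them by elements of $F$, and apply the inverse function theorem over $\Hc$. The resulting point is algebraic over $F$, and so lies in $B(F)$.

Let $b'\in B(F)$. It is defined over a finite extension of $k_0(u)$. By (RC2), $\mathcal X_{b'}$ has a point $z$ over a finite extension $\Hc'$ of $\Hc$ contained in $\Hc\bar k_0$. Scale $z$ so that its coordinates are integral and one of them is $1$. The equations of $\mathcal X_b$ take values at $z$ that tend to $0$ as $b'\to b$, uniformly in $z$ and $\Hc'$. Apply Lemma~\ref{lemma:newton}(1), with $h=0$, to the $m+1$ standard affine charts of $X_\Hc$. For $b'$ close enough to $b$ we obtain $X(\Hc')\neq\emptyset$.
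\end{proof}

\subsection{From local radicals to global radicals}

\begin{lemma}[{\bf Globalizing extensions}]\label{lemma:global}
Let $v\in\Mc$, and let $\Hc'/\Hc(v)$ be admissible. There is an admissible extension $L/K$ such that $\Hc'$ embeds in $\Hc(w)$ over $\Hc(v)$ for every $w\in\Mc_L$ above $v$.
\end{lemma}

\begin{proof}
Elements of $\Hc(v)$ close to $1$ are $n$th powers. By density, every $a\in\Hc(v)^\times$ is therefore an $n$th power times the image of some $\tilde a\in A$. If $L$ contains an $n$th root of $\tilde a$, then every $\Hc(w)$ contains an $n$th root of $a$.

In case (1), $K$ contains all roots of unity and $\Hc'$ is generated by radicals of elements of $\Hc(v)$. Adjoining the corresponding radicals to $K$ gives an abelian extension $L$.

In case (2), $\Hc'$ lies in a tower obtained by adjoining $\mu_n$ and then successive $n$th roots. Start with $L=K(\mu_n)$. Suppose that a given stage of the tower embeds in every $\Hc(w)$. Apply the first paragraph to $A_L$ at each of the finitely many $w$ above $v$, adjoin the resulting radicals to $L$, and take the Galois closure over $K$. This extension is solvable, and it accounts for the next stage.
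\end{proof}

\begin{corollary}[{\bf Points everywhere locally}]\label{cor:everywhere}
There is an admissible extension $L/K$ such that $X(\Hc(w))\neq\emptyset$ for every $w\in\Mc_L$.
\end{corollary}

\begin{proof}
Fix $v\in\Mc$. Proposition~\ref{prop:local} and Lemma~\ref{lemma:global} give an admissible $L_v$ such that $X$ has points at all $w\in\Mc_{L_v}$ above $v$. By Lemma~\ref{lemma:spread}, applied to an affine open of $X$, the set of $w\in\Mc_{L_v}$ with $X(\Hc(w))=\emptyset$ is closed. Its image in $\Mc$ is compact and misses $v$. The complements of finitely many of these images cover $\Mc$. Take the compositum of the corresponding fields $L_v$.
\end{proof}

\section{Gluing along rational curves}

In this section we turn local points into a global one. No hypothesis on $k$ is needed. Throughout, $X$ is a smooth projective $A$-scheme.

\subsection{Chart systems and their walls}

\begin{definition}[{\bf Chart system}]
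A \emph{chart system} for $X$ consists of nonzero elements $z_1,\dots,z_r\in A$ generating the unit ideal, affine opens $X_i\subset X$, and points $s_i\in X_i(\Oc(U_i))$, where $U_i$ is the rational subset
\[U_i=\{v\in\Dc: v(z_i)\le v(z_j)+1\text{ for all }j\}.\]
No compatibility among the $s_i$ is required.
\end{definition}

\begin{lemma}[{\bf Existence of chart systems}]\label{lemma:charts}
If $X(\Hc(v))\neq\emptyset$ for all $v\in\Mc$, then $X$ has a chart system.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:spread}, each $v\in\Mc$ has a wide neighborhood $V_v$ over which some affine open of $X$ has a point. The open set $V_v^\circ$ contains a neighborhood of $v$ defined by finitely many conditions $w(f)>0$ and $w(g)<0$, with $f,g\in A$. Replace each $f$ by $\delta^{-2}f^N$ and each $g$ by $\delta^2g^N$, for $N$ large. Then
\[v\in O_v:=\{w\in\Mc: w(f)>1,\ w(g)<-1\},\qquad \{w\in\Mc: w(f)\geq-1,\ w(g)\le1\}\subset V_v^\circ,\]
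where the conditions range over all the chosen $f$ and $g$.

Finitely many $O_v$ cover $\Mc$. Let $h_1,\dots,h_e$ be all the functions $f,g$ that define them. For $I\subset\{1,\dots,e\}$ put $z_I=\prod_{a\in I}h_a$, and discard those $z_I$ that are zero. The $z_I$ generate the unit ideal, since $z_\emptyset=1$. On $U_I$ we have $w(h_a)\le1$ for $a\in I$, and $w(h_a)\geq-1$ for $a\notin I$.

If $U_I$ is nonempty, it has a rank one point, which lies in some $O_v$ of the finite cover. The functions $f$ defining this $O_v$ must then have indices outside $I$, and the functions $g$ must have indices in $I$. Hence $U_I\cap\Mc\subset V_v^\circ$, and so $U_I\subset V_v$. Restricting the point over $V_v$ gives $s_I$.
\end{proof}

Given a chart system, choose \emph{weights} $\alpha_1,\dots,\alpha_r\in(0,1/2)$ such that $1,\alpha_1,\dots,\alpha_r$ are linearly independent over $\Q$. The \emph{wall} is the set
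\[\Xi=\{v\in\Mc:\ \min_i\,(v(z_i)+\alpha_i)\text{ is attained for at least two indices}\}.\]
The minimum is always finite, since the $z_i$ generate the unit ideal. By Lemma~\ref{lemma:irr}, $\Xi$ is finite and each $\xi\in\Xi$ is a valuation of $K$ of rational rank $2$. The minimum at $\xi$ is attained at exactly two indices $i<j$, since three indices would force rational rank at least $3$. We call $i,j$ the \emph{indices of $\xi$}. Both $U_i$ and $U_j$ are wide neighborhoods of $\xi$, because the weights differ by less than $1/2$.

\subsection{The gluing theorem}

\begin{theorem}[{\bf Gluing}]\label{thm:glue}
Fix a chart system for $X$ and weights as above. Suppose that for each $\xi\in\Xi$, with indices $i<j$, the points $s_i(\xi)$ and $s_j(\xi)$ are freely joined over $\Hc(\xi)$. Then $X(K)\neq\emptyset$.
\end{theorem}

\begin{proof}
We proceed in five steps.

\para{Step 1: Spreading out the curves}
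Let $\xi\in\Xi$ have indices $i<j$. By \eqref{eq:free} and \cite[II.1.7]{Ko}, the morphism
\[\ev\colon\Mor_A(\Pb^1,X)\to X\times_AX,\qquad f\mapsto(f(0),f(\infty)),\]
is smooth at the given curve. Choose an affine open neighborhood $H_\xi$ of this curve that maps smoothly to $X_i\times_AX_j$. In particular $H_\xi$ is smooth over $A$.

The fiber of $H_\xi$ over $(s_i,s_j)$ is a smooth affine $\Oc(U_i\cap U_j)$-scheme with an $\Hc(\xi)$-point. Lemma~\ref{lemma:spread} gives a wide neighborhood $V_\xi\subset U_i\cap U_j$ of $\xi$ and a point
\[f_\xi\in H_\xi(\Oc(V_\xi)),\qquad f_\xi(0)=s_i,\quad f_\xi(\infty)=s_j.\]
We shrink the $V_\xi$ so that they are pairwise disjoint.

\para{Step 2: The patches}
Let $\beta_i\in(0,1/2)$ be rational numbers close to the $\alpha_i$, and let $\eta\in(0,1/2)$ be a small rational number. Write $\varphi_i=v(z_i)+\beta_i$, and define rational subsets
\[P_i=\{\varphi_i+\eta\le\varphi_j\text{ for all }j\ne i\}\ \subset\ Q_i=\{\varphi_i\le\varphi_j+\eta\text{ for all }j\}\ \subset\ U_i.\]

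We claim that if $\beta$ is close enough to $\alpha$ and $\eta$ is small enough, then for $i<j$ the set $Q_i\cap Q_j$ lies in the union of those $V_\xi$ with indices $i,j$. Otherwise, letting $\beta\to\alpha$ and $\eta\to0$ and passing to generizations, we get a sequence of rank one points, lying in the corresponding sets $Q_i\cap Q_j$ but outside these $V_\xi^\circ$. A cluster point of the sequence in $\Mc$ is a wall point with indices $i,j$ that lies outside its own $V_\xi^\circ$. This is absurd.

Fix such $\beta$ and $\eta$. Since the $V_\xi$ are disjoint, no three of the $Q_i$ meet. For $\xi$ with indices $i<j$ put
\[N_\xi=Q_i\cap Q_j\cap V_\xi,\qquad W_{\xi,i}=N_\xi\cap P_i,\qquad W_{\xi,j}=N_\xi\cap P_j.\]
The $Q_i$ cover $\Dc$. A point of $Q_i$ outside $P_i$ lies in $Q_j$, where $j\neq i$ is chosen to minimize $\varphi_j$. Hence:
\begin{itemize}
\item $Q_i$ is the union of $P_i$ and those $N_\xi$ that have $i$ as an index.
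\item The $P_i$ and the $N_\xi$ together cover $\Dc$. The only overlaps between distinct members of this cover are the $W_{\xi,l}$, with $l$ an index of $\xi$.
\end{itemize}

Choose an integer $N>0$ that clears the denominators of $\eta$ and of all the $\beta_i$. Put
\[\tau_\xi=\delta^{N(\beta_j-\beta_i)}(z_j/z_i)^N\in\Oc(N_\xi)^\times.\]
We have $\varphi_j-\varphi_i=\eta$ on $W_{\xi,i}$, and $\varphi_j-\varphi_i=-\eta$ on $W_{\xi,j}$. So $\tau_\xi$ is topologically nilpotent in $\Oc(W_{\xi,i})$, and $\tau_\xi^{-1}$ is topologically nilpotent in $\Oc(W_{\xi,j})$.

\para{Step 3: The matching equations}
Embed $X_l$ in $\Ab^{n_l}_A$ and $H_\xi$ in $\Ab^{n_\xi}_A$. Apply Lemma~\ref{lemma:newton}(2) to $s_l$ over $\Oc(Q_l)$, and to $f_\xi$ over $\Oc(N_\xi)$. We get tangent modules $E_l,E_\xi$, projectors $\pi_l,\pi_\xi$, and power series $\sigma_l,\sigma_\xi$. For $U\subset Q_l$ rational, write $E_l(U)=E_l\otimes\Oc(U)$.

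For a curve $f$ parametrized by $H_\xi$, write $f^{(i)}(t)=f(t)$ and $f^{(j)}(t)=f(1/t)$. Thus $f^{(l)}(0)\in X_l$ for both indices $l$. The closed subset of $H_\xi\times\Ab^1$ where $f^{(l)}(t)\notin X_l$ is disjoint from $\{t=0\}$. It therefore lies in $\{1+tq=0\}$ for some $q\in\Oc(H_\xi)[t]$. Off this set, the coordinates of $f^{(l)}(t)$ are polynomials in $t$, in $(1+tq)^{-1}$ and in the coordinates of $f$. So for small $u_\xi$ and $t$, the point $\sigma_\xi(u_\xi)^{(l)}(t)$ lies in $X_l$ and is given by a convergent power series in $(u_\xi,t)$.

Consider the complete normed $A$-modules
\[\mathbf U=\bigoplus_l\Oc(P_l)^{n_l}\oplus\bigoplus_\xi\Oc(N_\xi)^{n_\xi},\qquad
\mathbf T=\bigoplus_{(\xi,l)}\Oc(W_{\xi,l}),\qquad
\mathbf E=\bigoplus_{(\xi,l)}E_l(W_{\xi,l}).\]
Define $\Psi$ on a neighborhood of $0$ in $\mathbf U\times\mathbf T$, with values in $\mathbf E$, by
\[\Psi(u,t)_{\xi,l}=\pi_l\Big(\sigma_l(u_l)-\sigma_\xi(u_\xi)^{(l)}(t_{\xi,l})\Big).\]
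Then $\Psi(0,0)=0$. By Lemma~\ref{lemma:newton}(3), if $(u,t)$ is small enough and $\Psi(u,t)=0$, then
\begin{equation}\label{eq:match}
\sigma_l(u_l)=\sigma_\xi(u_\xi)^{(l)}(t_{\xi,l})\quad\text{in }X(\Oc(W_{\xi,l}))\text{ for all }(\xi,l).
\end{equation}

\para{Step 4: Solving the equations}
The linear term of $\Psi(u,0)$ is the continuous $A$-linear map $\Lambda\colon\mathbf U\to\mathbf E$ given by
\[\Lambda(u)_{\xi,l}=\pi_l(u_l)-\theta_{\xi,l},\qquad(\theta_{\xi,i},\theta_{\xi,j})=d\ev(\pi_\xi(u_\xi)).\]
The element $\pi_l(u_l)\in E_l(P_l)$ is arbitrary. Since $\ev$ is smooth, the pair $(\theta_{\xi,i},\theta_{\xi,j})\in E_i(N_\xi)\oplus E_j(N_\xi)$ is also arbitrary. So the image of $\Lambda$ is the direct sum over $l$ of the images of the difference maps
\[E_l(P_l)\oplus\bigoplus_\xi E_l(N_\xi)\longrightarrow\bigoplus_\xi E_l(W_{\xi,l}),\]
where $\xi$ runs over the wall points with $l$ as an index. This is the \v{C}ech complex of a cover of $Q_l$ with no triple overlaps. By Theorem~\ref{thm:acyclic} it is surjective, and hence so is $\Lambda$.

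By the open mapping theorem \cite[Theorem 2.2.8]{KL}, there is a constant $C$ such that every $e\in\mathbf E$ has a preimage of norm at most $C\|e\|$. The map $\Psi$ is built from restriction maps and convergent power series. So for all sufficiently small $\epsilon>0$ we have
\begin{equation}\label{eq:lip}
\|\Psi(u,t)-\Psi(u',t)-\Lambda(u-u')\|\le\frac{\|u-u'\|}{2C}\qquad\text{when }\|u\|,\|u'\|,\|t\|\le\epsilon.
\end{equation}
Fix such an $\epsilon$, small enough also for \eqref{eq:match} to apply. For an integer $M$, put
\[t_{\xi,i}=\tau_\xi^M,\qquad t_{\xi,j}=\tau_\xi^{-M}.\]
By Step 2, $t\to0$ as $M\to\infty$. Choose $M$ so that $\|t\|\le\epsilon$ and $\|\Psi(0,t)\|\le\epsilon/C$.

Start with $u^{0}=0$. Given $u^\nu$, choose $\Delta^\nu$ with $\Lambda(\Delta^\nu)=-\Psi(u^\nu,t)$ and $\|\Delta^\nu\|\le C\|\Psi(u^\nu,t)\|$, and put $u^{\nu+1}=u^\nu+\Delta^\nu$. By \eqref{eq:lip} and the ultrametric inequality, induction gives
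\[\|u^\nu\|\le\epsilon,\qquad\|\Psi(u^\nu,t)\|\le2^{-\nu}\epsilon/C.\]
The $u^\nu$ converge to some $u$ with $\Psi(u,t)=0$.

\para{Step 5: The global point}
Consider the points
\[\sigma_l(u_l)\in X(\Oc(P_l)),\qquad \sigma_\xi(u_\xi)(\tau_\xi^M)\in X(\Oc(N_\xi)).\]
The second is the value of the rational curve $\sigma_\xi(u_\xi)$ at the unit $\tau_\xi^M$. By \eqref{eq:match} and our choice of $t$, these points agree on every overlap.

Embed $X$ in $\Pb^m_A$. The points then glue to an invertible sheaf on $\Dc$, together with $m+1$ generating sections that satisfy the equations of $X$. By Theorem~\ref{thm:acyclic}, these sections are elements of an invertible $A$-module, not all zero, and they satisfy the same equations. Tensoring with $K$ gives a point of $X(K)$.
\end{proof}

\section{Points by radicals}\label{section:proofs}

In this section we prove the results stated in the introduction.

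\subsection{Rationally connected varieties}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat complete normal rings and then descend.

\para{The complete normal case}
Choose $\delta$ as in Convention~\ref{conv} so that $X$ extends to a smooth projective $A$-scheme, again denoted $X$. By Corollary~\ref{cor:everywhere} there is an admissible $L/K$ such that $X$ has a point over $\Hc(w)$ for every $w\in\Mc_L$. By Lemma~\ref{lemma:charts}, $X$ has a chart system over $A_L$. Choose weights, and let $\Xi\subset\Mc_L$ be the wall.

Let $\xi\in\Xi$ have indices $i<j$, and let $v\in\Mc$ be its image. Since $\xi$ is a valuation of $L$, the variety $X_{\Hc(\xi)}$ is rationally connected. By (RC3), the points $s_i(\xi)$ and $s_j(\xi)$ are freely joined over a finite extension $F_\xi$ of $\Hc(\xi)$. We may take $F_\xi$ to be Galois over $\Hc(v)$. The value group of $v$ has rational rank $2$, so $v$ is not divisorial. By Lemma~\ref{lemma:nondiv}, $F_\xi/\Hc(v)$ is admissible.

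Apply Lemma~\ref{lemma:global} to each of the finitely many $F_\xi$. Let $L'$ be the compositum of $L$ with the resulting fields; it is admissible over $K$. Pull the chart system back to $\Dc_{L'}$ and keep the same weights. The new wall is the preimage of $\Xi$. If $w$ lies above $\xi$, then $\Hc(w)$ contains a copy of $F_\xi$. Since $F_\xi$ is normal over $\Hc(v)$, the embedding can be chosen over $\Hc(\xi)$. So Theorem~\ref{thm:glue} applies over $R_{L'}$, and $X(L')\neq\emptyset$.

\para{The henselian case}
The normalization of $R$ is finite over $R$. It is an excellent henselian local domain whose residue field is finite over $k$, so we may assume that $R$ is normal. Its completion is then a normal domain, with fraction field $\widehat K$. By the Artin approximation property of excellent henselian local rings \cite{Pp}, every $K$-scheme of finite type with a $\widehat K$-point has a $K$-point.

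By the first case, $X$ has a point over an admissible extension $\widehat L/\widehat K$, say with group $G$. Let $V$ be the open subset of the regular representation of $G$ over $K$ on which $G$ acts freely. Consider
\[Y=\Big(V\times\prod_{g\in G}X\Big)\Big/G,\]
where $G$ permutes the factors of the product. A normal basis of $\widehat L$ and a point of $X(\widehat L)$ give a $\widehat K$-point of $Y$. Hence $Y$ has a $K$-point. Its fiber is a $G$-torsor over $K$ that maps to $X$. A connected component of this torsor is a Galois extension of $K$ whose group is a subgroup of $G$, and $X$ has a point over it.
\end{proof}

\subsection{Forms of low degree}

We use the following theorem of Hogadi--Xu \cite[Theorem 1.2]{HX}. In characteristic $0$, a degeneration of rationally connected varieties contains a geometrically integral subvariety, defined over the ground field, whose resolution is rationally connected. In particular this holds for every hypersurface of degree $d\le n$ in $\Pb^n$.

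\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Let $\Omega$ be $K^{\ab}$ in case (1), and $K^{\solv}$ in case (2). Consider a form of degree $d$ in more than $d$ variables over $\Omega$. It is defined over a finite extension $L\subset\Omega$ of $K$. By the theorem just quoted, some rationally connected $L$-variety $Z$ maps to the hypersurface defined by the form.

The Weil restriction $X=\operatorname{Res}_{L/K}Z$ is geometrically a product of conjugates of $Z$, so it is a rationally connected $K$-variety. By Theorem~\ref{thm:main}, the set $X(\Omega)=Z(L\otimes_K\Omega)$ is nonempty. The multiplication map $L\otimes_K\Omega\to\Omega$ gives a point of $Z(\Omega)$, and hence a nontrivial zero of the form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $K=\C((x,y))$ and $t=y/x$. The order valuation of $K$ has residue field $\C(t)$. Extend it to $K^{\solv}$. The new residue field $\kappa$ is a prosolvable Galois extension of $\C(t)$.

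The polynomial $T^d+T$ has $d-1$ distinct critical values, so $T^d+T-t$ has Galois group $S_d$ over $\C(t)$. Since $d\geq5$, its Galois group over $\kappa$ contains $A_d$, and it stays irreducible over $\kappa$. Let $\theta$ be a root, and put
\[\Phi(z)=\operatorname{Norm}(z_1+z_2\theta+\dots+z_d\theta^{d-1})\in\C[t][z_1,\dots,z_d].\]
This form has no nontrivial zero over $\kappa$. For all but finitely many integers $c>0$, the form $\Phi+x^c(z_1^d+\dots+z_d^d)$ is nonsingular. Its reduction is $\Phi$, so it has no nontrivial zero over $K^{\solv}$.
\end{proof}

\subsection{Normal forms for Galois extensions}

\begin{proof}[Proof of Corollary~\ref{cor:Klein}]
Let $T$ be a $G$-torsor over $K=\C((x,y))$. The twist $(T\times V)/G$ is a rationally connected $K$-variety. By Theorem~\ref{thm:main} it has a point over $K^{\ab}$.

The field $K$ is large by \cite{Po}, and hence so is its algebraic extension $K^{\ab}$. This means that the rational points of a smooth connected variety are Zariski dense once there is one of them. So the open subset $(T\times V^\circ)/G$ has a point over a finite abelian extension $L$. Such a point is a $G$-equivariant map $T_L\to V^\circ$. It identifies $T_L$ with the fiber of $V^\circ\to V^\circ/G$ over an $L$-point.
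\end{proof}

\begin{thebibliography}{HHK}
\footnotesize

\bibitem[Ab]{Ab}
S. Abhyankar, On the valuations centered in a local domain, {\em Amer. J. Math.} 78 (1956), 321--348.

\bibitem[Ax]{Ax}
J. Ax, A field of cohomological dimension 1 which is not $C_1$, {\em Bull. Amer. Math. Soc.} 71 (1965), 717.

\bibitem[Be]{Be}
V. Berkovich, {\em Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[Br]{Br}
R. Brauer, A note on systems of homogeneous algebraic equations, {\em Bull. Amer. Math. Soc.} 51 (1945), 749--755.

\bibitem[CGR]{CGR}
V. Chernousov, P. Gille and Z. Reichstein, Resolving $G$-torsors by abelian base extensions, {\em J. Algebra} 296 (2006), 561--581.

\bibitem[CM]{CM}
J.-L. Colliot-Th\'el\`ene and D. Madore, Surfaces de Del Pezzo sans point rationnel sur un corps de dimension cohomologique un, {\em J. Inst. Math. Jussieu} 3 (2004), 1--16.

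\bibitem[COP]{COP}
J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in {\em Algebra, arithmetic and geometry (Mumbai, 2000)}, Tata Inst. Fund. Res., 2002, 185--217.

\bibitem[El]{El}
R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, {\em Ann. Sci. \'Ecole Norm. Sup.} 6 (1973), 553--603.

\bibitem[Fo]{Fo}
F. Forstneri\v{c}, {\em Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[GHS]{GHS}
T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, {\em J. Amer. Math. Soc.} 16 (2003), 57--67.

\bibitem[Ha]{Ha}
D. Harbater, On function fields with free absolute Galois groups, {\em J. Reine Angew. Math.} 632 (2009), 85--103.

\bibitem[HHK]{HHK}
D. Harbater, J. Hartmann and D. Krashen, Applications of patching to quadratic forms and central simple algebras, {\em Invent. Math.} 178 (2009), 231--263.

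\bibitem[HX]{HX}
A. Hogadi and C. Xu, Degenerations of rationally connected varieties, {\em Trans. Amer. Math. Soc.} 361 (2009), 3931--3949.

\bibitem[Hu]{Hu}
R. Huber, A generalization of formal schemes and rigid analytic varieties, {\em Math. Z.} 217 (1994), 513--551.

\bibitem[KL]{KL}
K. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: foundations, {\em Ast\'erisque} 371 (2015).

\bibitem[Kl]{Kl}
F. Klein, {\em Vorlesungen \"uber das Ikosaeder und die Aufl\"osung der Gleichungen vom f\"unften Grade}, Teubner, 1884.

\bibitem[Ko]{Ko}
J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[La]{La}
S. Lang, On quasi algebraic closure, {\em Ann. of Math.} 55 (1952), 373--390.

\bibitem[Li]{Li}
J. Lipman, Desingularization of two-dimensional schemes, {\em Ann. of Math.} 107 (1978), 151--207.

\bibitem[Me]{Me}
V. Mehmeti, Patching over Berkovich curves and quadratic forms, {\em Compos. Math.} 155 (2019), 2399--2438.

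\bibitem[Pa]{Pa}
A. P\'al, Solvable points on projective algebraic curves, {\em Canad. J. Math.} 56 (2004), 612--637.

\bibitem[Po]{Po}
F. Pop, Henselian implies large, {\em Ann. of Math.} 172 (2010), 2183--2195.

\bibitem[Pp]{Pp}
D. Popescu, General N\'eron desingularization and approximation, {\em Nagoya Math. J.} 104 (1986), 85--115.

\bibitem[RS]{RS}
M. Roth and J. Starr, Weak approximation and R-equivalence over function fields of curves, preprint, 2009.

\bibitem[Wo]{Wo}
T. Wooley, Solvable points on smooth projective varieties, {\em Monatsh. Math.} 180 (2016), 391--403.

\end{thebibliography}
\end{document}
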